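\documentclass[12pt,a4paper]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\let\eps\varepsilon
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\diamond$}}{\end{proof}}

\title{Tight cycles and expanders in sparse hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a weak form of expansion which can be arranged in any $k$-uniform hypergraph at almost no cost in average codegree. Once the codegrees are slightly more than logarithmic, it lets us join most pairs of ordered edges by tight paths of one prescribed length inside a random vertex set. We give two strengthenings of the hypergraph Erd\H{o}s--Gallai theorem of Allen, B\"ottcher, Cooley and Mycroft.

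Firstly, we use expansion to show that the Tur\'an number of the tight cycle of length $\ell$ is $(1+o(1))\frac{\ell}{k}\binom{n}{k-1}$ whenever $k$ divides $\ell$ and $\log n(\log\log n)^2\ll\ell\ll n$. The lower limit on $\ell$ is optimal up to a factor $(\log\log n)^3$. We also find that a hypergraph with no tight cycle has $O(n^{k-1}\log n(\log\log n)^2)$ edges, which improves Letzter's bound $O(n^{k-1}\log^5n)$ and is optimal up to the same factor.

Secondly, for $\alpha$ bounded away from $1$ we show that the edge density needed for a tight cycle of length $\alpha n$ is $\alpha-\Theta(\alpha^2)$.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about long tight cycles comes from the regularity method, in which a connected matching in a reduced hypergraph is converted into a cycle. This method says nothing about $k$-uniform hypergraphs with $o(n^k)$ edges. Its usual substitute in sparse problems is the theory of sublinear expanders, begun by Koml\'os and Szemer\'edi~\cite{KS}. Expanders have been used to find tight cycles~\cite{Letzter,ST}, but those arguments do not keep track of the leading constant or prescribe the length of the cycle.

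In this paper we show that one can do both, and that nearly logarithmic codegrees are enough. We begin with the resulting theorems on cycles and then describe the tools behind them.

\subsection{Cycles in graphs and hypergraphs}

Erd\H{o}s and Gallai~\cite{EG} proved that an $n$-vertex graph with more than $(\ell-1)(n-1)/2$ edges has a cycle of length at least $\ell$. In a $k$-uniform hypergraph, or \emph{$k$-graph}, the \emph{tight cycle} $C_\ell$ consists of $\ell>k$ cyclically ordered vertices, any $k$ consecutive of which form an edge. Allen, B\"ottcher, Cooley and Mycroft~\cite{ABCM} showed that for fixed $\delta>0$ and large $n$, any $(\alpha+\delta)\binom nk$ edges force a copy of $C_\ell$ for each $\ell\le\alpha n$ divisible by $k$. They conjectured that more than $\frac{\ell-k}{k}\binom n{k-1}$ edges always force a tight path on $\ell$ vertices, and that more than $\frac{\ell-1}{k}\binom{n-1}{k-1}$ edges force a tight cycle of length at least $\ell$.

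The statement on paths is a case of Kalai's conjecture. After progress by F\"uredi, Jiang, Kostochka, Mubayi and Verstra\"ete~\cite{FJKMV}, it was recently proved by an argument found by GPT-6 Astra and written up by Mubayi and Verstra\"ete~\cite{MV} (see also~\cite{Fred}). Cycles behave differently. Following work of Huang and Ma~\cite{HM}, Janzer~\cite{Janzer} constructed for each $k\ge3$ a $k$-graph with $\Omega(n^{k-1}\log n/\log\log n)$ edges and no tight cycle at all. The statement on cycles is therefore false for small $\ell$. How many edges force some tight cycle is a question of S\'os and of Verstra\"ete. Sudakov and Tomon~\cite{ST} gave the upper bound $n^{k-1+o(1)}$, and the best bound known to us is Letzter's $O(n^{k-1}\log^5n)$~\cite{Letzter}.

Our first result shows that the conjectured bound for cycles is asymptotically correct almost as soon as Janzer's construction allows, even when the length is prescribed. We write $\partial G$ for the set of $(k-1)$-sets lying in an edge of $G$, so that $|\partial G|\le\binom n{k-1}$.

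\begin{theorem}\label{thm:main}
For every $k\ge3$ there is a constant $C$ with the following property. Let $G$ be a $k$-graph on $n\ge k$ vertices, and let $\ell\ge C\log n(\log\log n)^2$ be divisible by $k$. If
\[e(G)>\Big(\frac{\ell}{k}+C\sqrt{\ell\log n}\,\log\ell\Big)|\partial G|\,,\]
then $G$ contains a tight cycle of length $\ell$.
\end{theorem}

For these lengths we may thus replace the constant $\delta$ of~\cite{ABCM} by $O(n^{-1/2}\log^{3/2}n)$, and no regularity lemma is needed. The main gain is for sublinear $\ell$, where Theorem~\ref{thm:main} gives the asymptotics of the Tur\'an number $\ex(n,C_\ell)$.

\begin{corollary}\label{cor:main}
Fix $k\ge3$ and let $n\to\infty$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $k$ divides $\ell$, $\ell=o(n)$ and $\ell/\big(\log n(\log\log n)^2\big)\to\infty$, then
\[\ex(n,C_\ell)=\big(1+o(1)\big)\frac{\ell}{k}\binom n{k-1}\,.\]
\item An $n$-vertex $k$-graph with no tight cycle has $O\big(n^{k-1}\log n(\log\log n)^2\big)$ edges.
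\end{enumerate}
\end{corollary}

For linear $\ell$, it was left open in~\cite{ABCM} whether the density $\alpha$ can be lowered. More is known in special cases. Lang, Schacht and Volec~\cite{LSV} proved that $3$-graphs of density above $5/8$ have a tightly connected matching of $n/4$ edges, which settles the case $k=3$, $\alpha=3/4$. Lin, Wang, Zhang and Zhou~\cite{LWZZ} found related results on large tight components for all $k$. Our second result lowers the density for every $k\ge3$ and every $0<\alpha<1$, by an amount which has the correct order for small $\alpha$.

\begin{theorem}\label{thm:linear}
For every $k\ge3$ and $\gamma>0$ there is $c>0$ such that for every $\delta>0$, all sufficiently large $n$ and all $\alpha\in[0,1-\gamma]$ the following holds. Every $n$-vertex $k$-graph with at least $(\alpha-c\alpha^2+\delta)\binom nk$ edges contains $C_\ell$ for each multiple $\ell$ of $k$ with $2k\le\ell\le\alpha n$.
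\end{theorem}

Since $\frac{\ell-1}{k}\binom{n-1}{k-1}=\frac{\ell-1}{n}\binom nk$, this proves the conjecture of~\cite{ABCM} on cycles exactly when $\gamma n\le\ell\le(1-\gamma)n$ and $n$ is large.

\subsection{Connecting in expanders}

To prove Theorem~\ref{thm:main} we take a long tight path from~\cite{MV} and join its ends through a random reservoir of vertices, a device familiar from~\cite{RRS}. Our \emph{Expander Lemma} arranges that both ends lie in one expander, and our \emph{Connecting Lemma} supplies the connection. The latter is the core of the paper.

We use several ideas from earlier work. Viewing edges as points joined by axis-parallel lines comes from~\cite{Letzter,ST}. Obtaining expansion from a maximal subgraph, and exploring it by sprinkling random sets, follows Tomon~\cite{Tomon}. To keep paths from repeating vertices at nearly logarithmic degree we adapt the thinning argument of Alon, Buci\'c, Sauermann, Zakharov and Zamir~\cite{ABSZZ} for rainbow cycles. A logarithmic potential like ours appears in Lin's short proof of their theorem~\cite{Lin}.

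In the rainbow problem the reachable set only grows with time. The set of edges reachable by a tight path of exactly a given length can shrink, and most of it may depend on a single vertex. We therefore replace this set by a weight function which is spread, in a sense similar to that of~\cite{FKNP}, and we carry out the thinning by taking a conditional expectation of this function.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} fixes notation and states the results we quote, and Section~\ref{sec:LB} gives constructions. We state the Expander Lemma and the Connecting Lemma in Section~\ref{sec:exp}, and deduce Theorem~\ref{thm:main} from them in Section~\ref{sec:EG}. Section~\ref{sec:linear}, which does not use expanders, proves Theorem~\ref{thm:linear}. The two lemmas are proved in Sections~\ref{sec:explemma} and~\ref{sec:connect}, and Section~\ref{sec:conclude} lists some open problems.

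\section{Preliminaries}\label{sec:prelim}

Throughout, $k\ge3$ and logarithms are natural. A \emph{$p$-random} subset of a set contains each element independently with probability $p$. We write $\ex(n,C_\ell)$ for the largest number of edges in an $n$-vertex $k$-graph without $C_\ell$. The \emph{density} of an $n$-vertex $k$-graph $G$ is $e(G)/\binom nk$.

A \emph{tight path} is a sequence of distinct vertices in which any $k$ consecutive vertices form an edge. We use the following case of Kalai's conjecture.

\begin{theorem}[{\cite[Theorem 2.1]{MV}}]\label{thm:path}
If a $k$-graph $H$ has no tight path with $t\ge1$ edges, then $e(H)\le\frac{t-1}{k}|\partial H|$.
\end{theorem}

Call two edges adjacent if they share $k-1$ vertices. The \emph{tight components} of a $k$-graph are the connected components under this relation. A \emph{fractional matching} gives non-negative weights to the edges, with total at most $1$ at each vertex. Its \emph{weight} is the sum over all edges. The next statement is obtained by combining the Regular Slice Lemma and the Cycle Embedding Lemma of~\cite{ABCM}, as is done in Section~5 of that paper. We need it only for Theorem~\ref{thm:linear}.

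\begin{lemma}[\cite{ABCM}]\label{lem:ABCM}
Given $k\ge3$, $\psi>0$ and $t_0$, let $n$ be sufficiently large. For every $n$-vertex $k$-graph $G$ of density $\rho$ there is a $k$-graph $R$ on $t\ge t_0$ vertices, of density at least $\rho-\psi$, with the following property. If a tight component of $R$ has a fractional matching of weight $\beta t/k$, then $G$ contains $C_\ell$ for each multiple $\ell$ of $k$ with $2k\le\ell\le(1-\psi)\beta n$.
\end{lemma}

\section{Lower bounds}\label{sec:LB}

\subsection{Lower bounds for Theorem~\ref{thm:main}}

Let $k$ divide $\ell$. As in~\cite{ABCM}, take all $k$-sets meeting a fixed set of $\ell/k-1$ vertices. This $k$-graph has no $\ell/k$ disjoint edges, and hence no $C_\ell$. If $\ell\to\infty$ and $\ell=o(n)$, it has $(1-o(1))\frac\ell k\binom n{k-1}$ edges. This is the lower bound in Corollary~\ref{cor:main}(a). The upper bound follows from Theorem~\ref{thm:main}, because $\sqrt{\ell\log n}\log\ell=o(\ell)$ in the stated range. For part~(b), apply the theorem with the least permitted $\ell$.

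Janzer's construction~\cite{Janzer} shows that the formula in part~(a) fails when $\ell=o(\log n/\log\log n)$. So the range in part~(a) and the bound in part~(b) are both optimal up to a factor $(\log\log n)^3$. Divisibility by $k$ is necessary, since the length of any tight cycle in a $k$-partite $k$-graph is a multiple of $k$.

\subsection{Lower bounds for Theorem~\ref{thm:linear}}

When $\ell\sim\alpha n$, the $k$-graph above has density tending to $1-(1-\alpha/k)^k\ge\alpha-\alpha^2/2$. Hence the term $c\alpha^2$ has the right order.

This construction is not optimal in general. For $k=3$, split the vertices into equal parts $V_1,\dots,V_r$ with $r\ge2$. Let a triple be an edge if the first part it meets contains at least two of its vertices. Adjacent edges have the same first part, so a tight cycle has two thirds of its vertices, or more, in one part. Its length is thus at most $\alpha n$, where $\alpha=3/(2r)$. The density tends to $\frac{3}{2r}-\frac1{2r^2}=\alpha-\frac29\alpha^2$. The case $r=2$ is the example of Han and Zhao~\cite{HZ} which shows that the bound $5/8$ in~\cite{LSV} is sharp.

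\section{Expanders}\label{sec:exp}

For a $k$-graph $H$, let $\vec H$ be the set of all $k$-tuples $x=(x_1,\dots,x_k)$ whose entries form an edge. In expressions such as $x\subseteq W$ we treat a tuple as its set of entries. For $E\subseteq\vec H$ and $i\in[k]$, an \emph{$i$-line} of $E$ is an equivalence class of $E$ under the relation of agreeing outside coordinate $i$. The \emph{boundary} of $S\subseteq E$ is
\[b(S)=\sum_{i=1}^k\ \sum_{i\text{-lines }J}\min\big(|J\cap S|,|J\setminus S|\big)\,.\]

\begin{definition}[Expander]
A non-empty set $E\subseteq\vec H$ is an \emph{$(a,d)$-expander} if each of its lines has at least $d$ elements, and $b(S)\ge a|S|\log(|E|/|S|)$ for every non-empty $S\subseteq E$.
\end{definition}

The \emph{components} of $\vec H$ are the connected components of the graph on $\vec H$ in which tuples are adjacent if they differ in one coordinate. Each line of $\vec H$ lies in one component. Its size is the number of edges containing the corresponding member of $\partial H$.

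\begin{lemma}[Expander Lemma]\label{lem:exp}
Let $0<\eps<1$ and $d>0$, and let $G$ be an $n$-vertex $k$-graph with $(1-\eps)e(G)>d|\partial G|$. Then $G$ has a subgraph $H$ with $e(H)>d|\partial H|$ such that every component of $\vec H$ is an $(a,d)$-expander, where $a=\eps/(k\cdot k!\log n)$.
\end{lemma}

Let $x,y\in\vec H$ and $t\ge1$. A \emph{$t$-path from $x$ to $y$} is a tight path in $H$ on $k(t+1)$ vertices which begins with $x$ and ends with $y$, each in its given order. Its other vertices form its \emph{interior}. The path goes \emph{through $W$} if its interior lies in $W$.

\begin{lemma}[Connecting Lemma]\label{lem:connect}
For every $k\ge3$ there is $K$ such that the following holds. Let $0<a\le1$ and $0<p\le1/4$, and put
\[\lambda=\log\frac1{ap}\qquad\text{and}\qquad L=\Big\lceil\frac{100k^2\lambda}{a}\Big\rceil\,.\]
Let $E\subseteq\vec H$ be an $(a,d)$-expander with $d\ge K\lambda^2/(ap)$ and $a\log|E|\le1$. Fix $x\in E$, and let $W$ be a $p$-random subset of $V(H)$. Then the expected number of $y\in E$ for which there is no $L$-path from $x$ to $y$ through $W$ is at most $p|E|$.
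\end{lemma}

Reversing every tuple of an $(a,d)$-expander gives an $(a,d)$-expander, and the reverse of a tight path is a tight path. So the lemma also holds for paths from $y$ to $x$.

\section{Erd\H{o}s--Gallai for sparse hypergraphs}\label{sec:EG}

We cannot choose the ends of the path given by Theorem~\ref{thm:path}. We therefore pick the reservoir first, and delete every edge which is poorly connected to it before looking for the path.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K$ be given by Lemma~\ref{lem:connect}. Choose $A$ large in terms of $k$ and $K$, and then $C$ large in terms of $A$. Write $\kappa=k\cdot k!$ and set
\[\eps=A\sqrt{\frac{\log n}{\ell}}\,\log\ell\,,\qquad a=\frac{\eps}{\kappa\log n}\,,\qquad p=\frac{\eps}{6\kappa}\,,\qquad d=(1+2\eps)\frac\ell k\,.\]
Since $ke(G)\le n|\partial G|$, the hypothesis forces $n>C$. The function $(\log\ell)/\sqrt\ell$ decreases for large $\ell$, so the lower bound on $\ell$ gives $\eps\le A(3+\log C)/\sqrt C\le1/4$.

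Define $\lambda$ and $L$ as in Lemma~\ref{lem:connect}. We have $ap=A^2\log^2\ell/(6\kappa^2\ell)$. Thus $1\le\lambda\le\log\ell$ and $\lambda^2/(ap)\le6\kappa^2\ell/A^2$. Both $\lambda/a$ and $1/(6p^2)$ are at most $\lambda^2/(ap)$, so our choice of $A$ gives
\begin{equation}\label{eq:const}
d\ge\frac{K\lambda^2}{ap}\,,\qquad 2kL\le\ell\,,\qquad p^2d\ge8k^2\,.
\end{equation}

By hypothesis $e(G)>(1+4\eps)\frac\ell k|\partial G|$, and hence $(1-\eps)e(G)>d|\partial G|$. Let $H$ be given by Lemma~\ref{lem:exp}. Each component $E$ of $\vec H$ has $|E|\le n^k$, so $a\log|E|\le1$ and Lemma~\ref{lem:connect} applies to it.

Place each vertex independently in one of $W^+$, $W^-$ and $W^0$, with probability $p$ each, and otherwise in $V'$. For a component $E$, let $E^0=\{y\in E:y\subseteq W^0\}$. Call $x\in E$ \emph{good} if
\begin{enumerate}[label=\rm(\roman*)]
\item $x\subseteq V'$,
\item $|E^0|\ge p^k|E|/2$,
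\item fewer than $p^k|E|/4$ tuples $y\in E^0$ lack an $L$-path from $x$ to $y$ through $W^+$, and
\item fewer than $p^k|E|/4$ tuples $y\in E^0$ lack an $L$-path from $y$ to $x$ through $W^-$.
\end{enumerate}

\begin{claim}\label{clm:good}
Each $x\in\vec H$ is good with probability at least $1-6kp$.
\end{claim}

\begin{claimproof}
Property~(i) fails with probability at most $3kp$.

Every line of $E$ has at least $d$ elements, so prescribing one more coordinate reduces a count of tuples by a factor of at least $d$. Hence any $j$ given vertices lie together in at most $(k/d)^j|E|$ tuples of $E$. We have $\Exp|E^0|=p^k|E|$ and
\[\frac{\Var|E^0|}{(p^k|E|)^2}\le\sum_{j=1}^k\binom kj\Big(\frac{k}{pd}\Big)^j\le\frac{2k^2}{pd}\,.\]
By Chebyshev's inequality and~\eqref{eq:const}, property~(ii) fails with probability at most $p$.

Whether there is an $L$-path from $x$ to $y$ through $W^+$ depends only on $W^+\setminus(x\cup y)$. It is therefore independent of the event $y\subseteq W^0$. By Lemma~\ref{lem:connect}, the number of tuples counted in~(iii) has expectation at most $p^{k+1}|E|$. So~(iii) fails with probability at most $4p$, and the same is true of~(iv). Finally $3kp+9p\le6kp$.
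\end{claimproof}

Let $H'$ consist of the edges of $H$ all of whose $k!$ orderings are good. By Claim~\ref{clm:good} we can fix the partition so that
\[e(H')\ge(1-\eps)e(H)>(1-\eps)d|\partial H|\ge\frac\ell k|\partial H'|\,.\]
By Theorem~\ref{thm:path}, $H'$ contains a tight path with $\ell$ edges. Take a subpath $P$ on exactly $\ell-k(2L-1)$ vertices. This number is a positive multiple of $k$ by~\eqref{eq:const}. Let $x$ and $x'$ be the first and last $k$-tuples of $P$.

Order each edge of $P$ by writing the $j$th vertex of $P$ in coordinate $j$ modulo $k$. Consecutive edges then differ in one coordinate, so $x$ and $x'$ lie in the same component $E$ of $\vec H$. Both are good. By (ii)--(iv) there is $y\in E^0$ with an $L$-path from $x'$ to $y$ through $W^+$ and an $L$-path from $y$ to $x$ through $W^-$. The sets $V',W^+,W^0,W^-$ are disjoint and $P$ lies in $V'$. So the three paths form a tight cycle, whose length is $\ell-k(2L-1)+2k(L-1)+k=\ell$.
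\end{proof}

\section{Cycles of linear length}\label{sec:linear}

In view of Lemma~\ref{lem:ABCM}, our task is to find a large fractional matching in one tight component.

\begin{lemma}\label{lem:comp}
For every $k\ge3$ and $\gamma>0$ there is $c>0$ such that the following holds for $0<\alpha\le1-\gamma$. If no tight component of a $t$-vertex $k$-graph $R$ has a fractional matching of weight more than $\alpha t/k$, then $k!\,e(R)\le(\alpha-c\alpha^2)t^k$.
\end{lemma}

With $c=0$ this follows from the shadow inequality of Frankl~\cite{Frankl} and of~\cite{ABCM}. We write that bound in a dual form which displays the slack. If the slack is small then the components look locally like cliques on $\alpha t$ vertices. An argument in the spirit of Fisher's inequality shows that such cliques cannot fit together.

\begin{proof}
Choose $\eps>0$ small in terms of $k$ and $\gamma$, and put $c=\eps^5/k^2$ and $\mu=\alpha/k$. Let $V=V(R)$, and give each $V^j$ the uniform probability measure. We denote concatenation of tuples by juxtaposition. Tuples with a repeated entry are not edges.

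By linear programming duality, each tight component $i$ has a function $w_i\colon V\to[0,\infty)$ with mean exactly $\mu$ whose sum over any edge of that component is at least $1$. We write $w_i(f)$ for the sum of $w_i$ over the entries of a tuple $f$. If $f\in V^{k-1}$ is an ordering of a member of $\partial R$, let its \emph{colour} $\chi(f)$ be the unique tight component with an edge containing $f$. All other members of $V^{k-1}$ get colour $0$, with $w_0\equiv\mu$. For $e\in V^k$, let $e^{(j)}$ be $e$ with its $j$th entry removed, and put
\[\Delta(e)=\sum_{j=1}^k w_{\chi(e^{(j)})}(e_j)-\one[e\text{ is an edge}]\,.\]
Then $\Delta\ge0$ and $\Exp\Delta=\alpha-k!\,e(R)/t^k$. Suppose for a contradiction that $\Exp\Delta<c\alpha^2$.

Consider $U\in V^{k-2}$ and a colour $i$ for which $N_i(U)=\{x:\chi(Ux)=i\}$ is non-empty. Let $s=s_i(U)$ be the measure of this set, and let $\tau=1-w_i(U)\le1$. The \emph{link} is the graph on $N_i(U)$ in which $x$ and $y$ are adjacent if $Uxy$ is an edge. Let $\phi$ be the measure of its set of ordered adjacent pairs, and put
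\[\Delta_i(U)=2\mu s-\tau\phi\,.\]
Adjacent pairs satisfy $w_i(x)+w_i(y)\ge\tau$, so $\Delta_i(U)\ge0$. Moreover $\sum_i\Delta_i(U)$ is the mean over $x,y\in V$ of
\[w_{\chi(Ux)}(y)+w_{\chi(Uy)}(x)-\big(1-w_{\chi(Ux)}(U)\big)\one[Uxy\text{ is an edge}]\le\Delta(Uxy)\,.\]
Call $(U,i)$ \emph{efficient} if $\Delta_i(U)\le\eps^4\mu^2s$. For random $U$ and $x$, the pair $(U,\chi(Ux))$ fails to be efficient with probability at most $\Exp\Delta/(\eps^4\mu^2)\le\eps$.

\begin{claim}\label{clm:efficient}
If $(U,i)$ is efficient, then $|\tau s-2\mu|\le\eps^4\mu$, and all $x\in N_i(U)$ outside a set of measure $3\eps s$ satisfy
\begin{equation}\label{eq:typical}
\tau/2\le w_i(x)\le(1+\eps)\tau/2\,.
\end{equation}
\end{claim}

\begin{claimproof}
We have $\tau\phi\ge(2-\eps^4)\mu s$ and $\phi\le s^2$. Hence $\tau>0$ and $\tau s\ge(2-\eps^4)\mu$.

The function $w_i/\tau$ is a fractional vertex cover of the link, with mean $\beta=\mu/\tau\ge\mu$. Every graph has an optimal fractional vertex cover with values in $\{0,\frac12,1\}$ (see~\cite{NT}). If this cover takes the value $1$ on a set of measure $u\le\beta$, then $\phi\le2us-u^2+4(\beta-u)^2$. The right side is convex in $u$, so $\phi\le\max(4\beta^2,2\beta s-\beta^2)$. Therefore
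\[\mu\min(2s-4\beta,\beta)\le\Delta_i(U)\le\eps^4\mu\beta\,.\]
It follows that $2s-4\beta\le\eps^4\beta$, and so $\tau s\le(2+\eps^4)\mu$.

Now $\phi\ge(2-\eps^4)\mu s/\tau\ge(1-\eps^4)s^2$. The vertices with $w_i(x)<\tau/2$ are independent in the link, so they have measure at most $\eps^2s$. Suppose those with $w_i(x)>(1+\eps)\tau/2$ have measure $\theta s$. Then
\[\mu\ge(1-\eps^2+\eps\theta)\frac{\tau s}2\ge(1-\eps^2+\eps\theta)\Big(1-\frac{\eps^4}2\Big)\mu\,,\]
which gives $\theta\le2\eps$.
\end{claimproof}

Call $f\in V^{k-1}$ of colour $i$ \emph{typical} if, for each way of removing one entry $x$ to leave a tuple $U$, the pair $(U,i)$ is efficient and~\eqref{eq:typical} holds. A random $f$ is typical with probability at least $1-4k\eps$.

For typical $f$, put $r=1-w_i(f)$. Then $\tau=r+w_i(x)$, so~\eqref{eq:typical} gives $r\le w_i(x)\le r+\eps$ for each entry $x$. Summing over the entries, we find $1/k-\eps\le r\le1/k$. Hence $|\tau-2/k|\le2\eps$. With Claim~\ref{clm:efficient} we obtain, for each such $x$ and $U$,
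\begin{equation}\label{eq:clique}
w_i(x)\ge\frac1{2k}\qquad\text{and}\qquad|s_i(U)-\alpha|\le2k\eps\alpha\,.
\end{equation}

Choose $S\in V^{k-3}$ and $u,v\in V$ independently at random. Let $Y$ be the set of $y$ such that $Suy$ and $Svy$ are typical and have different colours. Given $S,u,y$ with $Suy$ typical, \eqref{eq:clique} shows that $Svy$ has the same colour with probability at most $(1+2k\eps)\alpha$. So the expected measure of $Y$ is at least $1-8k\eps-(1+2k\eps)\alpha\ge\gamma/2$.

Partition $Y$ according to the pair $(\chi(Suy),\chi(Svy))$. By~\eqref{eq:clique}, each coordinate of this pair takes at most $2/\alpha$ values on $Y$, so there are at most $4/\alpha^2$ parts. Choose $y,y'\in V$ independently at random. By the Cauchy--Schwarz inequality, they lie in a common part of $Y$ with probability at least $\alpha^2\gamma^2/16$.

When they do, $Suyy'$ and $Svyy'$ cannot both be edges, since these edges would lie in one tight component. If $Suyy'$ is not an edge, then by~\eqref{eq:clique}
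\[\Delta(Suyy')\ge w_{\chi(Suy)}(y')=w_{\chi(Suy')}(y')\ge\frac1{2k}\,,\]
and likewise for $v$. Both $k$-tuples are uniformly distributed, so $2\Exp\Delta\ge\alpha^2\gamma^2/(32k)$. For small $\eps$ this contradicts $\Exp\Delta<c\alpha^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $c$ be given by Lemma~\ref{lem:comp} for $\gamma/2$. We may assume $\delta\le\gamma$. Put $\psi=\delta/4$, and take $t_0$ so that $k!\binom tk\ge(1-\psi)t^k$ for $t\ge t_0$. Lemma~\ref{lem:ABCM} gives $R$ with
\[k!\,e(R)\ge(\alpha-c\alpha^2+2\psi)t^k>(\beta-c\beta^2)t^k\,,\qquad\text{where }\beta=\alpha+\psi\le1-\gamma/2\,.\]
By Lemma~\ref{lem:comp}, some tight component of $R$ has a fractional matching of weight $\beta t/k$. Since $(1-\psi)\beta\ge\alpha$, Lemma~\ref{lem:ABCM} yields the required cycles.
\end{proof}

\section{Proof of the Expander Lemma}\label{sec:explemma}

We maximise a function which rewards edges, and penalises both large components and large shadows.

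\begin{proof}[Proof of Lemma~\ref{lem:exp}]
Let $\omega(s)=s-k!\,as\log s$, with $\omega(0)=0$. On the non-negative integers $\omega$ is subadditive and satisfies $\omega(s+1)\le\omega(s)+1$. Also $(1-\eps)s\le\omega(s)\le s$ for integers $0\le s\le n^k$. Choose $H\subseteq G$ to maximise
\[\Psi(H)=\sum_{\text{components }E\text{ of }\vec H}\omega(|E|)-k!\,d|\partial H|\,.\]
Then $k!\big(e(H)-d|\partial H|\big)\ge\Psi(H)\ge\Psi(G)>0$.

Suppose that $H'$ is obtained by deleting $j$ edges from $H$. Suppose also that $\mathcal P$ is a partition of $\vec H$ such that each component of $\vec{H'}$ lies in one part. The first two properties of $\omega$ give
\begin{equation}\label{eq:delete}
\Psi(H')\ge\sum_{P\in\mathcal P}\omega(|P|)-k!\,j-k!\,d|\partial H'|\,.
\end{equation}

First delete the $j$ edges containing a given member of $\partial H$, and let $\mathcal P$ be the partition into components. The shadow shrinks, so $\Psi(H')\ge\Psi(H)-k!\,j+k!\,d$. By maximality $j\ge d$. Thus all lines have at least $d$ elements.

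Next let $S$ be a non-empty subset of a component $E$. For each line $J$ of $E$, choose the smaller of $J\cap S$ and $J\setminus S$, and delete the edges underlying its tuples. We delete at most $b(S)$ edges, and afterwards no line meets both $S$ and $E\setminus S$. So in~\eqref{eq:delete} we may use the partition into components with $E$ split into $S$ and $E\setminus S$. By maximality,
\[k!\,b(S)\ge\omega(|S|)+\omega(|E\setminus S|)-\omega(|E|)\ge k!\,a|S|\log\frac{|E|}{|S|}\,.\qedhere\]
\end{proof}

\section{Proof of the Connecting Lemma}\label{sec:connect}

We build $W$ in $L-1$ rounds, and maintain a weight function on the tuples that can be reached so far. Each round has two stages. In the first we enlarge $W$ slightly and average the weight function. This lowers the weight of a tuple if its paths tend to collide with its possible extensions, and so leaves room to reroute the weight around such collisions. In the second stage we move the weight one step along a random walk, and use expansion to increase its total.

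Throughout this section $E\subseteq\vec H$ is an $(a,d)$-expander with $N=|E|$, where $d\ge300k$ and $a\log N\le1$. We write $V=V(H)$. For $f\colon E\to[0,\infty)$, the \emph{mass} of $f$ is $\|f\|=\sum_xf(x)$.

\subsection{Tools for working with expanders}

Let $P_i$ be the matrix which averages a function on $E$ over each $i$-line. It is a doubly stochastic orthogonal projection. Put $T=P_1P_2\cdots P_k$, and write $(fT)(y)=\sum_xf(x)T(x,y)$. Thus $T(x,y)$ is the probability of moving from $x$ to $y$ when coordinates $1,\dots,k$ are resampled in turn, each uniformly within the current line.

If $T(x,y)>0$, then all the tuples $(y_1,\dots,y_i,x_{i+1},\dots,x_k)$ lie in $E$. So if a tight path ends with $x$ and is disjoint from $y$, appending $y$ gives a tight path.

Say that $f\colon E\to[0,\infty)$ is \emph{$\Lambda$-spread} if for each $I\subseteq[k]$, the tuples with any prescribed entries in the coordinates $I$ have total weight at most $\Lambda d^{-|I|}$. A resampled coordinate takes any given value with conditional probability at most $1/d$. Hence each row $T(x,\cdot)$ is $1$-spread. So is each column, since the transpose of $T$ is $P_k\cdots P_1$. In particular $fT$ is $\|f\|$-spread, and for $A\subseteq V$ we have
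\begin{equation}\label{eq:hit}
\sum_{y:\,y\cap A\ne\emptyset}T(x,y)\le\frac{k|A|}{d}\,.
\end{equation}

Let $q=300k/d$. A \emph{sample} $Z$ consists of independent $q$-random sets $Z_1,\dots,Z_k\subseteq V$. It \emph{picks} $x$ if $x_i\in Z_i$ for all $i$. Put $Z(f)=q^{-k}\sum_{x\text{ picked}}f(x)$, so that $\Exp Z(f)=\|f\|$.

\begin{proposition}\label{prop:sample}
Let $f$ be $\Lambda$-spread with $\Lambda>0$. Then for each $x\in E$,
\[\Exp\big[Z(f)\mid Z\text{ picks }x\big]\le\|f\|+\frac{\Lambda}{256}\qquad\text{and}\qquad\Prob\big(Z(f)>0\big)\ge\frac{\|f\|}{\|f\|+\Lambda/256}\,.\]
\end{proposition}

\begin{proof}
Group the tuples by the set $I$ of coordinates in which they agree with $x$. The conditional expectation is then at most
\[\|f\|+\sum_{I\ne\emptyset}\Lambda(qd)^{-|I|}\le\|f\|+(e^{1/300}-1)\Lambda\le\|f\|+\frac\Lambda{256}\,.\]
Hence $\Exp Z(f)^2\le\|f\|(\|f\|+\Lambda/256)$, and the Cauchy--Schwarz inequality gives the second bound.
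\end{proof}

We use expansion only through the next statement. It says that $fT$ is far from being $\{0,1\}$-valued unless the mass of $f$ is close to $N$.

\begin{proposition}\label{prop:smooth}
For $f\colon E\to[0,1]$, let $\Gamma=\sum_y(fT)(y)\big(1-(fT)(y)\big)$. Then $\sum_xf(x)(1-f(x))\le\Gamma$. Moreover, if $1\le M\le N$ and $\big|M-\|f\|\big|\le\Gamma$, then
\[aM\log(N/M)\le3k^2\Gamma\,.\]
\end{proposition}

\begin{proof}
Put $f_0=f$ and $f_i=f_{i-1}P_i$. Each $P_i$ preserves mass and is an orthogonal projection, so
\[\Gamma=\sum_xf(x)(1-f(x))+\sum_{i=1}^k\|f_{i-1}-f_i\|_2^2\,.\]
This gives the first assertion.

Let $S=\{x:f(x)\ge1/2\}$. Pointwise, $(\one_S-f)^2\le f(1-f)$ and $|\one_S-f|\le2f(1-f)$. The first inequality and Cauchy--Schwarz give $\|\one_S-f_i\|_2^2\le(k+1)\Gamma$. Since $f_i$ is constant on each $i$-line $J$, that line contributes at least $\frac12\min(|J\cap S|,|J\setminus S|)$ to $\|\one_S-f_i\|_2^2$. Hence $b(S)\le2k(k+1)\Gamma$. The second inequality gives $\big||S|-M\big|\le3\Gamma$.

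Let $\eta(s)=s\log(N/s)$, with $\eta(0)=0$. If $|S|\le M$ then $\eta(M)-\eta(|S|)\le(M-|S|)\log N$. If $|S|>M$ then $\eta(M)-\eta(|S|)\le|S|-M$, because $\eta'\ge-1$ on $(0,N]$. As $1\le\log N\le1/a$, in both cases
\[a\eta(M)\le a\eta(|S|)+3\Gamma\le b(S)+3\Gamma\le3k^2\Gamma\,.\qedhere\]
\end{proof}

\subsection{Increasing the mass}

Call $f\colon E\to[0,1]$ \emph{admissible} if it is $256\|f\|$-spread. The admissible functions form a convex set containing $0$. We measure progress by the potential
\[\Phi(M)=\begin{cases}\log(N/M)&\text{if }1\le M\le N\,,\\ \log N+1-M&\text{if }0\le M\le1\,.\end{cases}\]
This function is convex and decreasing, and $1\le\Phi(0)\le2/a$. For $M>0$ it satisfies $\Phi(M)\le\log(N/M)$ and $|\Phi'(M)|\le1/M$. Also $\Phi(M)\ge1-M/N$ for all $M\in[0,N]$.

In the next lemma, $B(x)$ should be thought of as the set of tuples which cannot be appended to any path ending in $x$.

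\begin{lemma}\label{lem:grow}
Let $f$ be admissible with mass $M\ge1$. For each $x$ in the support of $f$, let $B(x)\subseteq E$ be such that
\[f(x)\le1-3\pi(x)\,,\qquad\text{where }\pi(x)=\sum_{y\in B(x)}T(x,y)\,.\]
Let $Z^1,\dots,Z^m$ be independent samples, where $m\ge256$, and put $\xi=5e^{-m/8192}$. Then there is an admissible function $f'$, determined by the samples, such that
\begin{enumerate}[label=\rm(\alph*)]
\item if $f'(y)>0$, then some $Z^j$ picks a tuple $x$ with $f(x)>0$, $T(x,y)>0$ and $y\notin B(x)$,
\item $\Prob(f'=0)\le\xi$, and
\item $\Exp\Phi(\|f'\|)\le\big(1-\frac{a}{24k^2}\big)\Phi(M)+2\xi\Phi(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first route the weight of each $x$ around $B(x)$. On the support of $f$ put
\[\hat f(x)=\frac{f(x)}{1-\pi(x)}\qquad\text{and}\qquad F(x,y)=\hat f(x)T(x,y)\one[y\notin B(x)]\,,\]
and let both vanish for other $x$. On the support we have $\pi<1/3$, and so $\hat f\le2f$ and $\hat f\le1-2\pi$. Note that $\sum_yF(x,y)=f(x)$. Put $g(y)=\sum_xF(x,y)$. Then $g\le\hat fT\le1$ and $\|g\|=M$.

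\begin{claim}\label{clm:gain}
The quantity $\Gamma=\sum_yg(y)(1-g(y))$ is at least $aM\Phi(M)/(6k^2)$.
\end{claim}

\begin{claimproof}
Let $\hat\Gamma$ be the quantity which Proposition~\ref{prop:smooth} associates with $\hat f$. Then
\[0\le\|\hat f\|-M=\sum_x\pi(x)\hat f(x)\le\frac12\sum_x\hat f(x)(1-\hat f(x))\le\frac{\hat\Gamma}2\,.\]
So that proposition gives $aM\Phi(M)\le3k^2\hat\Gamma$. Also
\[\Gamma=M-\|g\|_2^2\ge M-\|\hat fT\|_2^2=\hat\Gamma-(\|\hat f\|-M)\ge\hat\Gamma/2\,.\qedhere\]
\end{claimproof}

Let $Y=\{y:g(y)\ge1/32\}$. We aim to raise the weight to $1$ on $Y$, and to double it on average elsewhere. Since $g\le2fT$, the function $\one_Y\le32g$ is $64M$-spread.

For a sample $Z$, put $g_Z(y)=Z(F(\cdot,y))$. Then $\|g_Z\|=Z(f)$. Since $F(x,y)\le2f(x)T(x,y)$, the function $g_Z$ is $2Z(f)$-spread. Define
\[\sigma_Z(y)=\begin{cases}4g_Z(y)&\text{if }y\notin Y,\ g_Z(y)\le1/4\text{ and }Z(f)\le8M\,,\\0&\text{otherwise.}\end{cases}\]
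Then $\sigma_Z$ takes values in $[0,1]$, has mass at most $32M$, and is $64M$-spread.

\begin{claim}\label{clm:onesample}
If $y\in Y$ then $\Prob(g_Z(y)>0)\ge1/2$. If $y\notin Y$ then $\Exp\sigma_Z(y)\ge2g(y)$.
\end{claim}

\begin{claimproof}
The function $F(\cdot,y)\le T(\cdot,y)$ is $1$-spread and has mass $g(y)$. So the first statement follows from Proposition~\ref{prop:sample}.

Now let $y\notin Y$, and condition on $Z$ picking some given $x$. By the same proposition, the conditional expectations of $g_Z(y)$ and $Z(f)$ are at most $1/16$ and $2M$ respectively. By Markov's inequality, the event $\mathcal A$ that $g_Z(y)\le1/4$ and $Z(f)\le8M$ has conditional probability at least $1/2$. Hence
\[\Exp\sigma_Z(y)=4\sum_xF(x,y)\,\Prob(\mathcal A\mid Z\text{ picks }x)\ge2g(y)\,.\qedhere\]
\end{claimproof}

Let $Y'$ be the set of $y\in Y$ with $g_{Z^j}(y)>0$ for some $j$. Put $\sigma=\frac1m\sum_j\sigma_{Z^j}$ and $h=\one_{Y'}+\sigma$. Then $h$ takes values in $[0,1]$, is $128M$-spread, and has the property in~(a). Write
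\[X=\|\sigma\|\,,\qquad D=|Y\setminus Y'|\,,\qquad\nu=|Y|+\Exp X\,,\qquad z=\frac{\|h\|}{\nu}-1=\frac{X-\Exp X-D}{\nu}\,.\]
We have $\nu\le N$, since $\sigma\le1$ vanishes on $Y$. Let $M_0=\sum_{y\notin Y}g(y)$. Claim~\ref{clm:onesample} gives $\Exp X\ge2M_0$. As $\nu-M=\sum_{y\in Y}(1-g(y))+\Exp X-M_0$, we get
\begin{equation}\label{eq:nu}
\nu-M\ge\Gamma\qquad\text{and}\qquad\nu-M\ge\tfrac12\Exp X\,.
\end{equation}

Set $f'=h$ if $z\ge-1/2$, and $f'=0$ otherwise. In the first case $\|h\|\ge M/2$, so $f'$ is always admissible and satisfies~(a).

We have $0\le D\le\nu$, and $\Exp D\le2^{-m}\nu$ by Claim~\ref{clm:onesample}. The variable $X$ is the average of $m$ independent identically distributed variables with values in $[0,32\nu]$. By the inequalities of Markov and Hoeffding,
\[\Prob(z<-1/2)\le\Prob(D>\nu/4)+\Prob(X<\Exp X-\nu/4)\le4\cdot2^{-m}+e^{-m/8192}\le\xi\,.\]
This proves~(b).

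By~\eqref{eq:nu} we have $\Var X\le32\nu\,\Exp X/m\le64\nu(\nu-M)/m$. Therefore
\[\Exp z\ge-2^{-m}\qquad\text{and}\qquad\Exp z^2\le\frac{2\Var X+2\Exp D^2}{\nu^2}\le\frac12\Big(1-\frac M\nu\Big)+2\cdot2^{-m}\,.\]
If $z\ge-1/2$ then $\log(1+z)\ge z-z^2$, and otherwise $z^2-z>0$. So in all cases
\[\Phi(\|f'\|)\le\log(N/\nu)-z+z^2+\Phi(0)\one[z<-1/2]\,.\]
Also $\log(N/\nu)\le\Phi(M)-(1-M/\nu)$. Taking expectations, and using $3\cdot2^{-m}\le\xi\Phi(0)$, we obtain
\[\Exp\Phi(\|f'\|)\le\Phi(M)-\frac12\Big(1-\frac M\nu\Big)+2\xi\Phi(0)\,.\]
Finally, \eqref{eq:nu} and $\Gamma\le M$ give $1-M/\nu\ge\Gamma/(M+\Gamma)\ge\Gamma/(2M)$. Now~(c) follows from Claim~\ref{clm:gain}.
\end{proof}

\subsection{Avoiding repeated vertices}

It remains to set up the rounds so that the condition $f\le1-3\pi$ of Lemma~\ref{lem:grow} is met.

\begin{proof}[Proof of Lemma~\ref{lem:connect}]
Choose $K_0$ large in terms of $k$, and $K$ large in terms of $K_0$. Put $m=\lceil K_0\lambda\rceil$, and let $q$ and $\xi$ be as above. Since $\lambda>1$ and $d\ge K\lambda^2/(ap)$, we have
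\begin{equation}\label{eq:budget}
L(m+1)kq=\frac{300k^2L(m+1)}{d}\le p\,,\qquad\text{and in particular}\qquad\frac{k^2L}{d}\le\frac1{100}\,.
\end{equation}
Denote the fixed starting tuple by $x^0$. For $A\subseteq V$, let $R_t(A)$ be the set of $x\in E$ with a $t$-path from $x^0$ to $x$ through $A$. This set is increasing in $A$.

We construct random pairs $(W_t,\rho_t)$ for $1\le t\le L$ with the following property.

\medskip
\noindent$(\dagger)$ The set $W_t$ is $p_t$-random for some $p_t\le(t-1)(m+1)kq$, and $\rho_t$ is an admissible function supported on $R_t(W_t)$.
\medskip

Let $W_1=\emptyset$, and let $\rho_1$ be the restriction of $T(x^0,\cdot)$ to the tuples disjoint from $x^0$. It is $1$-spread, and has mass at least $1/2$ by~\eqref{eq:hit}. So $(\dagger)$ holds.

Suppose we have $(W_t,\rho_t)$ with $t<L$. Let $W'$ be the union of $W_t$ and a fresh $kq$-random set, and put
\[\bar\rho=\Exp[\rho_t\mid W']\,.\]
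By convexity $\bar\rho$ is admissible, and it is supported on $R_t(W')$ because $W_t\subseteq W'$.

For $x\in R_t(W')$, let $B(x)$ be the set of $y\in E$ which meet every $t$-path from $x^0$ to $x$ through $W'$. Let $B_1(x)$ consist of those $y\in B(x)$ which are disjoint from $x^0$ and $x$. Let $\pi(x)$ and $\pi_1(x)$ be the sums of $T(x,\cdot)$ over these two sets. Applying~\eqref{eq:hit} to the vertex set of one such path, and then to $x^0\cup x$, we get
\begin{equation}\label{eq:pi}
\pi_1(x)\le\pi(x)\le\frac1{100}\qquad\text{and}\qquad\pi(x)\le\pi_1(x)+\frac{2k^2}{d}\,.
\end{equation}

\begin{claim}\label{clm:thin}
For each $x\in R_t(W')$ we have $\bar\rho(x)\le1-4\pi_1(x)$.
\end{claim}

\begin{claimproof}
Condition on $W'$. Then $W_t$ is obtained by deleting each vertex of $W'$ independently with probability
\[\frac{(1-p_t)kq}{p_t+(1-p_t)kq}\ge kq\,,\]
where we used $p_t+kq\le p\le1/4$. So we can couple $W_t$ with a sample $Z$ in such a way that $W_t$ is disjoint from $Z_1\cup\dots\cup Z_k$.

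Each $y\in B_1(x)$ meets the interior of every $t$-path from $x^0$ to $x$ through $W'$. Hence if $Z$ picks some $y\in B_1(x)$, then $x\notin R_t(W_t)$. Apply Proposition~\ref{prop:sample} to the restriction of $T(x,\cdot)$ to $B_1(x)$. It shows that this happens with probability at least $\pi_1(x)/(\pi_1(x)+1/256)$, which is at least $4\pi_1(x)$ by~\eqref{eq:pi}. The claim follows since $\rho_t(x)\le\one[x\in R_t(W_t)]$.
\end{claimproof}

Take $m$ fresh samples, and let $W_{t+1}$ be the union of $W'$ and their $km$ sets. If $\bar\rho=0$, put $\rho_{t+1}=0$. Otherwise let $f=(1-6k^2/d)\bar\rho$. By Claim~\ref{clm:thin} and~\eqref{eq:pi}, on the support of $f$ we have
\[f\le1-6k^2/d-3\pi_1\le1-3\pi\,.\]
If $\|f\|<1$, rescale $f$ to have mass $1$. Its values are then at most $256d^{-k}\le1/2$, so it is still admissible and the inequality $f\le1-3\pi$ still holds. In either case, the bound $|\Phi'(M)|\le1/M$ gives
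\[\Phi(\|f\|)\le\Phi(\|\bar\rho\|)+12k^2/d\,.\]

Both $f$ and the sets $B(x)$ are determined by $W'$, so they are independent of the samples. Let $\rho_{t+1}$ be the function $f'$ given by Lemma~\ref{lem:grow}. If $\rho_{t+1}(y)>0$, then by part~(a) of that lemma there is $x\in R_t(W')$ with $x\subseteq W_{t+1}$, $T(x,y)>0$ and $y\notin B(x)$. So some $t$-path from $x^0$ to $x$ through $W'$ is disjoint from $y$. Appending $y$ shows that $y\in R_{t+1}(W_{t+1})$. Thus $(\dagger)$ is maintained.

We now follow the potential. If $\bar\rho=0$ then $\rho_t=0$ almost surely. So Lemma~\ref{lem:grow}(b) and induction give $\Prob(\bar\rho=0)\le\Prob(\rho_t=0)\le(t-1)\xi$. Put $u_t=\Exp\Phi(\|\rho_t\|)$. By Jensen's inequality, $\Exp\Phi(\|\bar\rho\|)\le u_t$. We use Lemma~\ref{lem:grow}(c) when $\bar\rho\ne0$, and the bound $\Phi\le\Phi(0)$ when $\bar\rho=0$, to obtain
\[u_{t+1}\le\Big(1-\frac a{24k^2}\Big)u_t+\frac{12k^2}{d}+L\xi\Phi(0)\,.\]
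Since $u_1\le\Phi(0)\le2/a$ and $L-1\ge72k^2\lambda/a$, iteration gives
\[u_L\le\frac{2(ap)^3}{a}+\frac{288k^4}{ad}+\frac{48k^2L\xi}{a^2}\,.\]
The first term is at most $p/8$, and the second is at most $p/4$ by the choice of $K$. For the third, note that $L\le101k^2/(a^2p)$, $\xi\le5(ap)^{K_0/8192}$ and $ap\le1/4$. So it is at most $p/4$ by the choice of $K_0$. Hence $u_L\le p$.

By $(\dagger)$ we have $|R_L(W_L)|\ge\|\rho_L\|$, and therefore
\[\Exp|E\setminus R_L(W_L)|\le N\,\Exp\big(1-\|\rho_L\|/N\big)\le Nu_L\le pN\,.\]
As $p_L\le p$ by~\eqref{eq:budget}, we can couple $W_L$ to be a subset of $W$. This completes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

\paragraph{\bf Shorter cycles}
The two factors $\log\log n$ in Theorem~\ref{thm:main} have different origins. One comes from the number of rounds needed to reduce the potential from $\log n$ to a small constant, and it is also present in the rainbow cycle bound of~\cite{ABSZZ}. The other comes from the $m$ samples used in each round to keep the process alive, and may be easier to remove.

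\begin{problem}
Does the formula of Corollary~\ref{cor:main}(a) hold whenever $k$ divides $\ell$, $\ell=o(n)$ and $\ell/\log n\to\infty$?
\end{problem}

\paragraph{\bf The limiting density}
Theorem~\ref{thm:linear} finds only the order of the second term. The problem of determining the limiting density, raised for paths in $3$-graphs in~\cite{ABCM}, is not solved here. The construction of Section~\ref{sec:LB} suggests a first step.

\begin{problem}
For $k=3$, is the limiting density which forces a tight cycle of length at least $\alpha n$ equal to $\alpha-\frac29\alpha^2+O(\alpha^3)$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{ABCM} P.~Allen, J.~B\"ottcher, O.~Cooley, and R.~Mycroft, \emph{Tight cycles and regular slices in dense hypergraphs}, J. Combin. Theory Ser. A \textbf{149} (2017), 30--100; arXiv:1411.4957.

\bibitem{ABSZZ} N.~Alon, M.~Buci\'c, L.~Sauermann, D.~Zakharov, and O.~Zamir, \emph{Essentially tight bounds for rainbow cycles in proper edge-colourings}, Proc. Lond. Math. Soc. (3) \textbf{130} (2025), e70044.

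\bibitem{EG} P.~Erd\H{o}s and T.~Gallai, \emph{On maximal paths and circuits of graphs}, Acta Math. Acad. Sci. Hungar. \textbf{10} (1959), 337--356.

\bibitem{Frankl} P.~Frankl, \emph{Improved bounds for Erd\H{o}s' matching conjecture}, J. Combin. Theory Ser. A \textbf{120} (2013), 1068--1072.

\bibitem{FKNP} K.~Frankston, J.~Kahn, B.~Narayanan, and J.~Park, \emph{Thresholds versus fractional expectation-thresholds}, Ann. of Math. (2) \textbf{194} (2021), 475--495.

\bibitem{Fred} B.~Frederickson, \emph{Erd\H{o}s--S\'os via random cyclic orderings}, arXiv:2609.21159.

\bibitem{FJKMV} Z.~F\"uredi, T.~Jiang, A.~Kostochka, D.~Mubayi, and J.~Verstra\"ete, \emph{Tight paths in convex geometric hypergraphs}, Adv. Comb. (2020), Paper No.~1.

\bibitem{HZ} J.~Han and Y.~Zhao, \emph{Forbidding Hamilton cycles in uniform hypergraphs}, J. Combin. Theory Ser. A \textbf{143} (2016), 107--115.

\bibitem{HM} H.~Huang and J.~Ma, \emph{On tight cycles in hypergraphs}, SIAM J. Discrete Math. \textbf{33} (2019), 230--237.

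\bibitem{Janzer} B.~Janzer, \emph{Large hypergraphs without tight cycles}, Comb. Theory \textbf{1} (2021); arXiv:2012.07726.

\bibitem{KS} J.~Koml\'os and E.~Szemer\'edi, \emph{Topological cliques in graphs II}, Combin. Probab. Comput. \textbf{5} (1996), 79--90.

\bibitem{LSV} R.~Lang, M.~Schacht, and J.~Volec, \emph{Tight Hamiltonicity from dense links of triples}, arXiv:2403.14518.

\bibitem{Letzter} S.~Letzter, \emph{Hypergraphs with no tight cycles}, Proc. Amer. Math. Soc. \textbf{151} (2023), 455--462.

\bibitem{Lin} A.~D. Lin, \emph{A short proof and generalization of the rainbow cycle theorem and improved bounds for binary even-query LCCs}, arXiv:2611.05034.

\bibitem{LWZZ} H.~Lin, G.~Wang, J.~Zhang, and W.~Zhou, \emph{Large tight components and Dirac thresholds for tight Hamilton cycles}, arXiv:2610.38560.

\bibitem{MV} D.~Mubayi and J.~Verstra\"ete, \emph{Kalai's conjecture for tight trees}, arXiv:2609.08012.

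\bibitem{NT} G.~L. Nemhauser and L.~E. Trotter, \emph{Properties of vertex packing and independence system polyhedra}, Math. Programming \textbf{6} (1974), 48--61.

\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski, and E.~Szemer\'edi, \emph{An approximate Dirac-type theorem for $k$-uniform hypergraphs}, Combinatorica \textbf{28} (2008), 229--260.

\bibitem{ST} B.~Sudakov and I.~Tomon, \emph{The extremal number of tight cycles}, Int. Math. Res. Not. (2022), 9663--9684.

\bibitem{Tomon} I.~Tomon, \emph{Robust (rainbow) subdivisions and simplicial cycles}, Adv. Comb. (2024); arXiv:2201.12309.

\end{thebibliography}

\end{document}
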